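# Existence of vectorial absolute minimisers in $L^\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\|Du\|_{L^\infty}$ has an absolute minimiser for arbitrary Lipschitz boundary data with values in $\mathbb R^N$, on every bounded open subset of $\mathbb R^n$, for all $n,N\ge2$. The result holds for the Euclidean and the operator norm, and for derivatives of any order. In particular, vector-valued absolutely minimising Lipschitz extensions always exist. We also show that absolute minimisers can be non-unique and nowhere $C^1$, even for polynomial data on a cube.

## 1. Introduction

Let $n\ge2$ and $N,k\ge1$, and let $\Omega\subset\mathbb R^n$ be bounded and open. Let $\mathbb E$ be the space of symmetric $k$-linear maps $(\mathbb R^n)^k\to\mathbb R^N$. We write $X[e^k]=X(e,\dots,e)$ and $b\otimes e^k=b\otimes e\otimes\dots\otimes e$. Fix a norm $H$ on $\mathbb E$ such that
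$$|X[e^k]|\le H(X),\qquad H(b\otimes e^k)=|b|\qquad(X\in\mathbb E,\ b\in\mathbb R^N,\ |e|=1).\tag{1}$$
The Euclidean (Frobenius) norm and the operator norm satisfy (1), as do all Schatten norms of a gradient or of a scalar Hessian. For open $V\subset\Omega$ put
$$E(u,V)=\operatorname*{ess\,sup}_V H(D^ku),\qquad J\varphi=(\varphi,D\varphi,\dots,D^{k-1}\varphi),$$
$$W_0(V)=\{\varphi\in W^{k,\infty}(\mathbb R^n;\mathbb R^N):J\varphi=0\text{ outside }V\}.$$

A map $u\in W^{k,\infty}(\Omega;\mathbb R^N)$ is *minimal on $V$* if $E(u,V)\le E(u+\varphi,V)$ for all $\varphi\in W_0(V)$. It is an *absolute minimiser* if it is minimal on every open $V\subset\Omega$, including $\Omega$ itself. Many authors require this only for $V\Subset\Omega$. We then speak of an *interior absolute minimiser*.

### Previous results

For $N=k=1$, existence and uniqueness go back to Aronsson [2] and Jensen [10], and general functionals are treated in [3]. Existence is also known in one space dimension [1, 3, 12], and for special higher-order functionals, such as those that depend on the Hessian only through the Laplacian [11].

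For Lipschitz extensions, Naor and Sheffield [19] treated maps into trees, and Hirn and Le Gruyer [9] constructed approximate absolute minimisers. Sheffield and Smart [20] treated vector-valued maps on finite graphs. They also observed that vector-valued absolutely minimising Lipschitz extensions need not be unique.

Existence for $n,N\ge2$ has remained open, even for $\|Du\|_{L^\infty}$. It is stated as open in [13], along with uniqueness for the Euclidean norm, and again in the 2026 papers [4, 17]. In [4], Carano, Katzourakis and Moser also list the case $N=1$, $n,k\ge2$ as open. They prove existence for a weaker notion, in which $\varphi$ must have compact support in $V$. Every map with $H(D^ku)$ constant has that weaker property.

### Results

**Theorem A.** *Suppose $N\ge2$ or $k\ge3$. For every $g\in W^{k,\infty}(\Omega;\mathbb R^N)$ there is an absolute minimiser in $g+W_0(\Omega)$.*

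We give $g+W_0(\Omega)$ the distance $\|u-v\|=\sup|J(u-v)|$. Each $E(\cdot,V)$ is convex and lower semicontinuous, and the sublevel sets of $E(\cdot,\Omega)$ are compact. A property is *typical* if it holds on a residual set. A *domain* is a nonempty connected open set.

**Theorem B.** *Suppose $(k,N)\ne(1,1)$. Let $\Omega$ be a bounded domain, and suppose $g\in W^{k,\infty}(\Omega;\mathbb R^N)$ satisfies $E(g,B)<L$ for every ball $B\Subset\Omega$. A typical element $u$ of*
$$\mathcal X=\{u\in g+W_0(\Omega):E(u,\Omega)\le L\}$$
*has the following properties.*

1. *$H(D^ku)=L$ a.e., and $u$ is not $C^k$ on any ball.*
2. *$u$ is an interior absolute minimiser.*
3. *If $N\ge2$ or $k\ge3$, then $u$ is minimal on every open $V\subset\Omega$ with $|\Omega\setminus V|>0$.*

**Corollary C.**

(a) *For $N\ge2$, every Lipschitz map $\partial\Omega\to\mathbb R^N$ has a Lipschitz extension $u$ with $\operatorname{Lip}(u,V)=\operatorname{Lip}(u,\partial V)$ for every open $V\subset\Omega$.*

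(b) *Suppose $N\ge2$ or $k\ge3$. Let $\Omega=(0,1)^n$ and $g=a\,x_1^{k+1}/(k+1)!$, where $|a|=1$. Then $g+W_0(\Omega)$ contains uncountably many absolute minimisers that are not $C^k$ on any ball.*

(c) *For $N=1$ and $k=2$, interior absolute minimisers exist for all data $g\in W^{2,\infty}(\Omega)$.*

In case (c) we obtain only the interior notion. We do not claim that our maps are limits of $p$-harmonic maps, or that they are tight in the sense of [20].

### Method

Clark and Katzourakis [5] rescale the $L^p$ Euler–Lagrange equations and obtain in the limit a tensor-valued measure solving a divergence system. The approximating measures are aligned with the highest derivative of the minimiser. Related measures appear in [8, 13, 17]. Such a measure is a certificate of minimality: a variation that lowers the supremum pairs negatively with it, while the divergence system controls the pairing.

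Lemmas 3 and 4 below use a similar pairing. Instead of extracting one measure from a minimiser by letting $p\to\infty$, we build a map that carries many approximate certificates, on balls and on curves. They force a unique continuation property: a variation that lowers the energy cannot vanish on a set of positive measure.

The construction uses the corrugations of Nash and Kuiper [16, 18] and the Baire category method [6, 14, 15]. Theorem A then follows from a transfinite version of the "steepest part first" procedure used on graphs in [20].

**Conventions.** In Sections 2–5 we work in the setting of Theorem B and normalise $L=1$. Constants $C$ depend only on $n,N,k,H$. Distances in $\mathbb E$ are measured with $H$. The first basis vector of $\mathbb R^N$ is $a$, and $(F)_B$ is the average of $F$ over $B$.

## 2. Flexibility

Let $\mathcal X_0$ be the set of $v\in\mathcal X\cap C^\infty(\Omega)$ with $H(D^kv)<1$ at every point of $\Omega$.

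**Lemma 1.** *$\mathcal X_0$ is dense in $\mathcal X$.*

*Proof.* Replacing $u\in\mathcal X$ by $(1-t)u+tg$ with $t>0$ small, we may assume $E(u,B)<1$ for all balls $B\Subset\Omega$. Take a locally finite partition of unity $\chi_i\in C_c^\infty(B_i)$, with balls $B_i\Subset\Omega$. Put $v=u+\sum\chi_i(u_i-u)$, where $u_i$ is a mollification of $u$. Then $v$ is smooth and
$$D^kv=\sum\chi_iD^ku_i+\sum R_i.$$
Here $R_i$ is supported in $\operatorname{supp}\chi_i$ and tends to zero uniformly with the $i$-th mollification radius.

For small radii, the first sum has $H$-norm at most the continuous function $\sum\chi_iE(u,B_i)<1$. We can therefore choose the radii so that $H(D^kv)<1$ and $|J(v-u)|\le\min\{\varepsilon,\operatorname{dist}(\cdot,\partial\Omega)\}$. The zero extension of $v-u$ then lies in $W_0(\Omega)$. ∎

The next lemma makes $D^kv$ small along a path. Its first step is an elementary case of holonomic approximation [7].

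**Lemma 2.** *Let $v\in\mathcal X_0$, let $T\subset\Omega$ be a domain, let $x,y\in T$ (possibly equal), and let $\varepsilon>0$. There is $v'\in\mathcal X_0$ such that:*

- *$v'-v\in C_c^\infty(T)$ and $\|v'-v\|<\varepsilon$;*
- *$\operatorname{dist}(D^kv',[0,1]\,D^kv)<\varepsilon$ at every point;*
- *$H(D^kv')<\varepsilon$ along some path in $T$ from $x$ to $y$.*

*Proof.* Shrinking $T$ and $\varepsilon$, we may assume $T\Subset\Omega$ and $E(v,T)+\varepsilon<1$. The condition $v'\in\mathcal X_0$ then follows from the others.

*Step 1.* We find a constant $M$ with the following property. For every domain $T'\subset T$ containing $x$ and $y$, there is $w\in C_c^\infty(T')$ such that $\|w\|<\varepsilon$, $H(D^kw)\le M$, and $H(D^k(v+w))<\varepsilon/2$ along a path in $T'$ from $x$ to $y$.

Replace the middle third of each edge of the grid with vertices $\mathbb Z^n$ by an embedded serpentine arc. Do this periodically, with each arc staying within distance $1/10$ of the middle third and containing $m$ disjoint straight segments of length $1/4$. Call the resulting graph $\mathcal W$.

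Near the modified edge from $p$ to $p'$, define $\chi_p$ as follows. It equals $1$ near $p$, drops smoothly by $1/m$ along each of the $m$ segments, and is locally constant elsewhere. Set $\chi_{p'}=1-\chi_p$ there, and let all other $\chi_{p''}$ vanish there. After multiplying by a periodic cutoff, we have functions $\chi_p=\chi_0(\cdot-p)\in C_c^\infty(B(p,2))$ with
$$\sum_p\chi_p=1\ \text{ near }\mathcal W,\qquad |D^j\chi_p|\le C/m\ \text{ on }\mathcal W\quad(1\le j\le k).$$

Choose Euclidean coordinates with $x=0$ and $y$ on a coordinate axis. Let $\rho\to0$ through values with $y\in\rho\mathbb Z^n$. Let $\xi\in C_c^\infty(T';[0,1])$ equal $1$ near a path from $x$ to $y$. Let $P_p$ be the Taylor polynomial of $v$ of degree $k-1$ at $\rho p$, and set
$$w=\xi\sum_p\chi_p(\cdot/\rho)\,(P_p-v).$$

On the support of the $p$-th term, $|D^j(P_p-v)|\le C\rho^{k-j}$ for $j\le k$. Hence $\|w\|\to0$, and $H(D^kw)\le M$ for small $\rho$, where $M$ depends on $\chi_0$ but not on $T'$.

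On the part of $\rho\mathcal W$ interior to $\{\xi=1\}$, the Leibniz rule and $D^kP_p=0$ give $H(D^k(v+w))\le C/m$. For small $\rho$ this part contains a path from $x$ to $y$. Taking $m$ with $C/m<\varepsilon/2$ completes Step 1.

*Step 2.* Put $T_0=T$. Apply Step 1 in $T_{i-1}$ to get $w_i$. Choose a domain $T_i\subset T_{i-1}$, containing $x$ and $y$, on which $H(D^k(v+w_i))<\varepsilon/2$. Fix an integer $l>2M/\varepsilon$ and put $v'=v+l^{-1}\sum_{i=1}^lw_i$.

On $T_i\setminus T_{i+1}$, where $0\le i<l$, the terms $w_j$ with $j\ge i+2$ vanish. Hence
$$H\big(D^kv'-(1-i/l)D^kv\big)\le\varepsilon/2+M/l<\varepsilon$$
there. On $T_l$ we have $H(D^kv')<\varepsilon/2$. ∎

**Proof of Theorem B(1).** We use the continuity-point argument of [14]. The function $u\mapsto\int_\Omega|D^ku|^2$ is lower semicontinuous on $\mathcal X$, so it is continuous at a typical $u$. At such a point, $u_i\to u$ in $\mathcal X$ implies $D^ku_i\to D^ku$ in $L^2$.

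Suppose $H(D^ku)<1-2c$ on a set of positive measure, where $c>0$. Take $u_i\in\mathcal X_0$ tending to $u$. For large $i$, the open sets $\{H(D^ku_i)<1-c\}$ have measure bounded below. Fill at least half of each by finitely many disjoint small cubes.

Fix a nonzero $w\in C_c^\infty((0,1)^n;\mathbb R^N)$ with $H(D^kw)<c$. On each cube $p+(0,\rho)^n$, add $\rho^kw((\cdot-p)/\rho)$ to $u_i$. If the cubes are small enough, we get $u_i'\to u$ in $\mathcal X$ with $\|D^k(u_i'-u_i)\|_{L^2}$ bounded below. This is a contradiction, so $H(D^ku)=1$ a.e.

For a ball $B\subset\Omega$, consider the set of $u\in\mathcal X$ with $H((D^ku)_{B'})\ge1/2$ for all balls $B'\subset B$. It is closed, and it is nowhere dense by Lemmas 1 and 2. A map with $H(D^ku)=1$ a.e. that is $C^k$ on some ball belongs to such a set for some rational $B$. ∎

## 3. Two certificates

For $\varphi\in W^{k,\infty}_{\rm loc}(\Omega;\mathbb R^N)$, let $V_\varphi$ be the open set $\{J\varphi\ne0\}$. Given $u\in\mathcal X$ and $0\le s<1$, call $\varphi$ an *$s$-variation of $u$* if
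$$H(D^ku+D^k\varphi)\le s\quad\text{a.e. in }V_\varphi.$$
Since $D^k\varphi=0$ a.e. outside $V_\varphi$, an $s$-variation satisfies $H(D^k\varphi)\le2$ a.e. If $u$ is not minimal on $V$, then for some rational $s<1$ it has an $s$-variation with $\emptyset\ne V_\varphi\subset V$.

### Certificates on balls

**Lemma 3.** *For each $s<1$ there is $\kappa=\kappa(s)\in(0,1)$ with the following property. Let $\varphi$ be an $s$-variation of $u\in\mathcal X$, and let $B(x,r_0)\subset\Omega$. Suppose*
$$|V_\varphi\cap B(x,r_0)|\le\kappa|B(x,r_0)|,\qquad H\big((D^ku)_{B(x,r)}\big)\ge1-\kappa^2\quad(0<r\le r_0).$$
*Then $J\varphi(x)=0$.*

*Proof.* Write $B_r=B(x,r)$ and $V=V_\varphi$. Suppose $r\le r_0$ and $|V\cap B_r|\le\kappa|B_r|$. Choose a linear functional $\Xi\le H$ on $\mathbb E$ that agrees with $H$ at $(D^ku)_{B_r}$. Almost everywhere,
$$(1-s)\mathbf 1_V\le\big(1-\Xi(D^ku)\big)-\Xi(D^k\varphi),$$
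and the first term on the right is nonnegative.

Take $\chi\in C_c^\infty(B_{3r/4};[0,1])$ with $\chi=1$ on $B_{r/2}$ and $|D\chi|\le C/r$. Multiplying by $\chi$ and integrating by parts once gives
$$(1-s)|V\cap B_{r/2}|\le\kappa^2|B_r|+\frac Cr\int_{B_{3r/4}}|D^{k-1}\varphi|.$$
If $2\kappa^{1/n}<1/4$, every point of $B_{3r/4}$ is within distance $2\kappa^{1/n}r$ of $B_r\setminus V$. So $|D^{k-1}\varphi|\le C\kappa^{1/n}r\,\mathbf 1_V$ on $B_{3r/4}$. Therefore
$$\frac{|V\cap B_{r/2}|}{|B_{r/2}|}\le\frac{C}{1-s}\big(\kappa^2+\kappa^{1+1/n}\big)\le\kappa,$$
provided $\kappa$ is small.

By induction, $V$ has density at most $\kappa$ in every ball $B_{2^{-i}r_0}$. Since $V$ is open, $x\notin V$. ∎

### Certificates on curves

We define a profile $q(\beta,t)\in\mathbb R^N$, $1$-periodic in $t$, for $\beta$ in an interval $I$.

- If $N\ge2$, regard $\mathbb C$ as a subspace of $\mathbb R^N$ with $a=1$. Let $I=[0,\pi]$ and $q(\beta,t)=e^{i\beta\Lambda(t)}$, where $\Lambda(t)=4\operatorname{dist}(t,\mathbb Z)-1$.
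- If $N=1$, let $I=[0,\frac12]$. Put $q(\beta,t)=-1$ if the fractional part $\{t\}$ is less than $\beta$, and $q(\beta,t)=1$ otherwise.

In both cases $|q|=1$ and $q(0,t)=a$. The mean of $q(\beta,\cdot)$ is $\mu(\beta)a$, where $\mu(\beta)=\sin\beta/\beta$ or $\mu(\beta)=1-2\beta$ respectively. Thus $\mu$ is a decreasing homeomorphism of $I$ onto $[0,1]$.

**Lemma 4.** *Let $0\le s<\lambda<1$, $0<\varepsilon\le(\lambda-s)/20$ and $\eta>0$. On an open set $O\subset\Omega$, let $f:O\to\mathbb R$ and $\beta:O\to I$ be smooth, with $\nabla f\ne0$, and put $\nu=\nabla f/|\nabla f|$. If $(k,N)=(2,1)$, assume $\beta\equiv\frac12$. Suppose $u\in\mathcal X$ satisfies*
$$H\big(D^ku-\lambda\,q(\beta,f/\eta)\otimes\nu^k\big)\le5\varepsilon\quad\text{a.e. in }O.\tag{2}$$
*Let $\gamma_c:[-R,R]\to O$, $c\in[c_0,c_1]$, be a smooth family of regular curves. Suppose that $f$ and $f-\eta\beta$ have positive derivative along the curves, and that the unit tangent $\mathbf t$ satisfies $|(\mathbf t\cdot\nu)^k-1|<\varepsilon$.*

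*If an $s$-variation $\varphi$ of $u$ has $J\varphi=0$ on $\gamma_{c_1}$ and at the endpoints of all the curves, then $J\varphi=0$ on all the curves.*

*Proof.* Write $q$ for $q(\beta,f/\eta)$ and put $\delta=(\lambda-s)/2$. Consider subarcs $\gamma:[0,d]\to O$ of the curves, parametrised by arclength, with $d\le d_0$ and $\gamma((0,d))\subset V_\varphi$. Put
$$e=\gamma'(0),\qquad\omega=\sup|\gamma'-e|,\qquad\psi_j(t)=D^j\varphi(\gamma(t))[e^j]\quad(0\le j\le k-1).$$
By compactness, $\omega\to0$ uniformly as $d_0\to0$. All smallness conditions on $d_0$ below are uniform over the family.

*Step 1: a sign condition.* For small $d_0$ there are a unit vector $b\in\mathbb R^N$ and a monic polynomial $p$ of degree $i\le k-1$, with all roots in $[0,d]$, such that
$$\operatorname{sgn}p(t)\;b\cdot q(\gamma(t))\ge1-\varepsilon\quad\text{for a.e. }t.$$
If $N\ge2$, then $q$ is continuous, and we take $p=1$ and $b=q(\gamma(0))$. If $N=1$, then $q$ can jump only where $f/\eta$ or $f/\eta-\beta$ is an integer. On a short arc this happens at most twice, and at most once if $\beta\equiv\frac12$. We take the sign changes as the roots of $p$ and choose $b=\pm1$ accordingly.

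For small $d_0$ we also have $|(e\cdot\nu)^k-1|<\varepsilon$ near the arc. By (1) and (2),
$$|D^k\varphi[e^k]+\lambda q|\le s+6\varepsilon\quad\text{a.e. in }V_\varphi\text{ near the arc}.$$
Mollify $\varphi$ near any point of $\gamma((0,d))$ other than the possible jump points, differentiate along $\gamma$, and pass to the limit. This gives
$$|\psi_{k-1}'+\lambda q(\gamma)|\le s+6\varepsilon+C\omega\quad\text{a.e. on }(0,d).$$
Hence, for small $d_0$,
$$\operatorname{sgn}p\;\,b\cdot\psi_{k-1}'\le s-\lambda+7\varepsilon+C\omega\le-\delta\quad\text{a.e. on }(0,d).\tag{3}$$

*Step 2: $J\varphi$ cannot vanish at both ends of such an arc.* Suppose it does. Then $|D^j\varphi|\le Cd^{k-j}$ on the arc for $j\le k-1$, and so
$$|\psi_j'-\psi_{j+1}|\le C\omega\,d^{k-j-1}\qquad(j\le k-2).$$
Also $|p^{(l)}|\le Cd^{i-l}$ on $[0,d]$. Integrate by parts $i$ times in $\int_0^dp\,\psi_{k-1}'$, each time replacing $\psi_{j+1}$ by $\psi_j'$. All boundary terms vanish, and so does the last integral $\int_0^dp^{(i)}\psi_{k-1-i}'$. Thus
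$$\Big|\int_0^dp\,\psi_{k-1}'\Big|\le C\omega\,d^{i+1}.$$
By (3), the left side is at least $\delta\int_0^d|p|\ge\delta d^{i+1}/C$. This is impossible if $d_0$ is small. Fix such a $d_0$.

*Step 3: sliding.* Let $F(c)=\max_{\gamma_c}|J\varphi|$, and suppose $F(c)>0$. The endpoints of $\gamma_c$ lie outside $V_\varphi$. By Step 2, every maximal subarc of $\gamma_c$ in $V_\varphi$ is longer than $d_0$.

Apply (3) to a piece of length $d_0$ of such a subarc. On some interval of length at least $d_0/k$ the polynomial $p$ has constant sign, and there $b\cdot\psi_{k-1}$ changes by at least $\delta d_0/k$. Hence $F(c)\ge\delta d_0/(2k)$.

The continuous function $F$ therefore omits the interval $(0,\delta d_0/(2k))$. Since $F(c_1)=0$, it vanishes identically. ∎

## 4. Building the certificates

**Proposition 5.** *Let $0\le s<\lambda<1$ and $\varepsilon=\min\{\lambda-s,1-\lambda\}/20$. Let $v\in\mathcal X_0$, let $z\ne y$ be points of $\Omega$, and let $G\subset\Omega$ be a neighbourhood of $z$. Assume one of the following:*

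*(I) $N\ge2$ or $k\ge3$, and $D^kv(z)=\lambda\,a\otimes e_2^k$;*

*(II) $(k,N)=(2,1)$ and $H(D^kv(z))<\varepsilon$.*

*Then there is $\varrho>0$ such that, for every $\sigma>0$, there are $u\in\mathcal X$ with $\|u-v\|<\sigma$ and a compact set $\Gamma\subset G$ satisfying:*
$$\text{every $s$-variation $\varphi$ of $u$ with $J\varphi=0$ on $\Gamma$ has }J\varphi(y)=0.\tag{4}$$
*In case (I), moreover, $u=v$ outside an open set that has measure less than $\sigma$ and distance at least $\varrho$ from $\Gamma$.*

*Proof.* Assume $z=0$. Put $A=\lambda a\otimes e_2^k$ in case (I) and $A=0$ in case (II). Choose $R>0$ so that $\overline B(0,3R)\subset G\setminus\{y\}$ and $H(D^kv-A)<\varepsilon$ on this ball.

Identify the $(x_1,x_2)$-plane with $\mathbb C$, and let $Q=[0,R]\times[-R,R]$ in this plane. Let $\Gamma_0$ be the union of the three sides of $Q$ other than the side on $\{x_1=0\}$. Put $\varrho=R/4$.

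We flatten $v$ along an arc from $0$ to $y$, push a thin finger out of $Q$ along this arc, and corrugate along the resulting surface.

*Step 1: a flat arc.* Choose $r<R/2$ with $|B(0,r)|<\sigma/2$. Apply Lemma 2 in $B(0,r)$, with both points equal to $0$, to get $v_1$. Choose $r_1<r/2$ such that $H(D^kv_1)<\varepsilon$ on $B(0,2r_1)$.

Join $-r_1e_1$ to $-3Re_1$ by a segment, and continue to $y$ inside the connected set $\Omega\setminus\overline B(0,2R)$ by a polygonal path. Let $T\subset\Omega$ be a connected open neighbourhood of the whole path, so thin that
$$|T|<\sigma/2,\qquad\overline T\cap Q=\emptyset,\qquad\operatorname{dist}(T,\Gamma_0)>R/2.$$
Apply Lemma 2 to $v_1$ in $T$, with the points $-r_1e_1$ and $y$, to get $v_2$. In both applications use the tolerance $\min\{\varepsilon,\sigma/3\}$.

Put $\mathcal N=B(0,r)\cup T$. Then $v_2-v\in C_c^\infty(\mathcal N)$, and
$$\operatorname{dist}(D^kv_2,[0,1]A)<2\varepsilon\quad\text{in a neighbourhood of }Q.\tag{5}$$
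The open set $P=\{x\in\mathcal N:H(D^kv_2(x))<2\varepsilon\}$ contains $B(0,2r_1)$. It also contains a path from $-r_1e_1$ to $y$ that avoids $Q$.

Thus $y$ and the half-open segment $[-r_1,0)e_1$ lie in one component of $P\setminus Q$. Apply to the segment a compactly supported diffeomorphism of this component that takes $-r_1e_1$ to $y$. We obtain a smooth embedded unit-speed arc $\alpha:[-\ell,0]\to P$ with
$$\alpha(-\ell)=y,\qquad\alpha(t)=te_1\ \text{ near }t=0,\qquad\alpha([-\ell,0))\cap Q=\emptyset.$$

*Step 2: the curves.* Extend $\alpha$ by $te_1$ for $t>0$, and smoothly a little beyond $-\ell$. Choose a smooth orthonormal normal frame $\mathbf n_2,\dots,\mathbf n_n$ along $\alpha$ that equals $e_2,\dots,e_n$ on a neighbourhood of $[0,\infty)$. Set
$$\Psi(x)=\alpha(x_1)+\sum_{j\ge2}x_j\mathbf n_j(x_1).$$
Then $\Psi$ is the identity on a half-space $\{x_1>-t_0\}$ with $t_0>0$. On the compact set $K=Q\cup[-\ell,0]e_1$, it is injective and $D\Psi$ is orthogonal. So $\Psi$ maps a neighbourhood of $K$ diffeomorphically into $\Omega$.

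For small $h>0$, consider
$$Z(\zeta)=\zeta+h\log\zeta\qquad(\operatorname{Re}\zeta>0).$$
This holomorphic map is injective, because $\operatorname{Re}Z'>0$ on a convex set. Let $c_0\in(0,R)$ solve $Z(c_0)=-\ell$, and put $Q_h=[c_0,R]\times[-R,R]$. Uniformly for $\zeta\in Q_h$, as $h\to0$:

- if $|\zeta|\ge h$, then $Z(\zeta)=\zeta+o(1)$;
- if $|\zeta|<h$, then $-\ell\le\operatorname{Re}Z(\zeta)\le h$ and $|\operatorname{Im}Z(\zeta)|\le3h$;
- if $|\zeta|\ge r_1$, then $Z'(\zeta)=1+o(1)$.

In particular, $Z(Q_h)$ lies within distance $o(1)$ of $K$. For small $h$, the map
$$\Theta(\zeta,x')=\Psi(Z(\zeta),x'),\qquad x'\in\mathbb R^{n-2},$$
is therefore a diffeomorphism from a neighbourhood of $Q_h\times\{0\}$ into $\Omega$. Define
$$\Sigma=\Theta(Q_h\times\{0\}),\qquad\gamma_c(\tau)=\Theta(c+i\tau,0),\qquad f(\Theta(\zeta,x'))=\operatorname{Im}\zeta,$$
where $c\in[c_0,R]$ and $|\tau|\le R$. Then $f(\gamma_c(\tau))=\tau$ and $\gamma_{c_0}(0)=y$.

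Let $\Gamma$ consist of the curve $\gamma_R$ and the endpoints of all the curves. For small $h$ it lies within distance $R/4$ of $\Gamma_0$. Hence $\Gamma\subset G$ and $\operatorname{dist}(\Gamma,\mathcal N)\ge\varrho$.

Since $Z$ is conformal, the unit tangent $\mathbf t$ and the vector $\nu=\nabla f/|\nabla f|$ are the normalisations of $D\Psi\,(iZ')$ and $(D\Psi)^{-\mathsf T}(iZ')$. The matrix $D\Psi$ is within $o(1)$ of an orthogonal matrix on $Z(Q_h)$. So $\mathbf t-\nu=o(1)$ uniformly on $\Sigma$.

The points of $\Sigma$ with $|\zeta|\le r_1$ lie within $o(1)$ of the compact set $\overline B(0,r_1)\cup\alpha([-\ell,0])\subset P$. Hence they lie in $P$. The other points equal $\zeta+o(1)$, and there $\nu=e_2+o(1)$ and (5) applies.

We can therefore fix $h$ so small that $|(\mathbf t\cdot\nu)^k-1|<\varepsilon$ on $\Sigma$, and that at every point of $\Sigma$ some $\beta\in I$ satisfies
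$$H\big(D^kv_2-\lambda\mu(\beta)\,a\otimes\nu^k\big)<3\varepsilon.\tag{6}$$
In case (II) we can take $\beta=\frac12$ everywhere. In case (I) we can take $\beta=0$ on $\Sigma\setminus\mathcal N$, because there $|\zeta|>r_1$ and $D^kv_2=D^kv$.

Condition (6) is open in the space variable. At each point the admissible values of $\beta$ form an interval, since $\mu$ is monotone. A partition of unity thus gives a smooth function $\beta:O\to I$ satisfying (6) on a neighbourhood $O\Subset\Omega$ of $\Sigma$. We take $\beta\equiv\frac12$ in case (II), and $\beta=0$ outside $\mathcal N$ in case (I).

*Step 3: corrugation.* Let $U(\beta,\cdot)$ be the $1$-periodic function of mean zero with
$$\partial_t^kU(\beta,t)=q(\beta,t)-\mu(\beta)a.$$
Note that $U(0,\cdot)=0$. If $N\ge2$, then $U$ is $C^k$. If $N=1$, then $U=2\big(S(t)-S(t-\beta)\big)$, where $S\in W^{k,\infty}(\mathbb R)$ is the periodic mean-zero $k$-th primitive of $\{t\}-\frac12$.

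Take $\chi\in C_c^\infty(O;[0,1])$ equal to $1$ near $\Sigma$, and put
$$u=v_2+w,\qquad w=\lambda\chi\,\eta^k|\nabla f|^{-k}\,U(\beta,f/\eta).$$
For small $\eta$, the function $f-\eta\beta$ has nonzero gradient on $\operatorname{supp}\chi$ and positive derivative along the curves. The chain rule gives $w\in W^{k,\infty}$, with $\|w\|=O(\eta)$ and
$$D^kw=\lambda\chi\,\big(q(\beta,f/\eta)-\mu(\beta)a\big)\otimes\nu^k+O(\eta)\quad\text{a.e.}$$
Together with (6), this shows that for small $\eta$
$$H\Big(D^ku-\lambda\big(\chi q+(1-\chi)\mu(\beta)a\big)\otimes\nu^k\Big)\le5\varepsilon\quad\text{a.e. in }O.$$

By (1), $H(D^ku)\le\lambda+5\varepsilon<1$ a.e. in $O$. Outside $O$ we have $u=v_2$. Hence $u\in\mathcal X$, and $\|u-v\|<\sigma$ for small $\eta$. Lemma 4 applies in the interior of $\{\chi=1\}$ and gives (4). In case (I), $u=v$ outside $\mathcal N$, and $|\mathcal N|<\sigma$. ∎

## 5. Proof of Theorem B(2) and B(3)

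We use the following compactness fact. Suppose $u_i\to u$ in $\mathcal X$, and let $\varphi_i$ be $s$-variations of $u_i$ such that each $J\varphi_i$ has a zero in a fixed ball $B\Subset\Omega$. Since $\Omega$ is connected and $H(D^k\varphi_i)\le2$, a subsequence converges in $C^{k-1}_{\rm loc}$ to some $\varphi$. Every compact subset of $V_\varphi$ lies in $V_{\varphi_i}$ for large $i$. By lower semicontinuity,
$$\varphi\text{ is an $s$-variation of }u,\qquad|V_\varphi\cap B|\le\liminf|V_{\varphi_i}\cap B|.\tag{7}$$

### The case $N\ge2$ or $k\ge3$

It suffices to prove part 3, which implies part 2. Fix $s\in[0,1)$, a ball $B=B(x_0,3r_0)\Subset\Omega$, a point $y\in\Omega$ and an integer $j\ge1$. Let $\kappa=\kappa(s)$ be as in Lemma 3, and put $\kappa_1=\kappa^2/(16\cdot9^n)$.

Let $\mathcal F$ be the set of $u\in\mathcal X$ that satisfy $H((D^ku)_B)\ge1-\kappa_1$ and have an $s$-variation $\varphi$ with
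$$|V_\varphi\cap B|\le\kappa|B(x_0,r_0)|,\qquad|J\varphi(y)|\ge1/j.\tag{8}$$
By (7), $\mathcal F$ is closed. We show that every $u_0\in\mathcal F$ is a limit of maps outside $\mathcal F$. For $v\in\mathcal X$ and $x\in B(x_0,r_0)$, write
$$\underline H_v(x)=\inf_{0<r\le r_0}H\big((D^kv)_{B(x,r)}\big).$$
This function is continuous in $x$ when $v\in\mathcal X_0$.

*Step 1: a good point.* Choose $v\in\mathcal X_0$ so close to $u_0$ that $H((D^kv)_B)>1-2\kappa_1$. Choose a linear functional $\Xi\le H$ that agrees with $H$ at $(D^kv)_B$. The nonnegative function $(1-\Xi(D^kv))\mathbf 1_B$ has integral at most $2\kappa_1|B|$.

By the Hardy–Littlewood weak-type inequality, its maximal function exceeds $\kappa^2/4$ on a set of measure at most
$$3^n\cdot\frac4{\kappa^2}\cdot2\kappa_1|B|=\tfrac12|B(x_0,r_0)|.$$
So there is $z\in B(x_0,r_0)\setminus\{y\}$ with $\underline H_v(z)\ge1-\kappa^2/4$.

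*Step 2: rotating $D^kv(z)$.* The open shell $\{1-\kappa^2/2<H<1\}\subset\mathbb E$ is path connected and contains $D^kv(z)$. Fix $\lambda$ with $\max\{s,1-\kappa^2/2\}<\lambda<1$. Join $D^kv(z)$ to $\lambda a\otimes e_2^k$ by a path in the shell. Choose $\theta>0$ so that the closed $2\theta$-neighbourhood of the path lies in the shell.

Fix $\chi\in C_c^\infty(B(0,1))$ equal to $1$ near $0$. Choose points $A_0=D^kv(z),A_1,\dots,A_m=\lambda a\otimes e_2^k$ on the path, so closely spaced that the maps
$$w_i(x)=\chi(x)\,(A_{i+1}-A_i)[x^k]/k!$$
satisfy $H(D^kw_i)<\theta$.

Suppose $v\in\mathcal X_0$ has $D^kv(z)=A_i$ and $\underline H_v(z)>1-\kappa^2/2$. Choose $r'\le r_0$ with $H(D^kv-A_i)<\theta$ on $B(z,r')$. Add $\rho^kw_i((\cdot-z)/\rho)$ to $v$, where $\rho<r'$. The new map lies in $\mathcal X_0$, and its $k$-th derivative at $z$ is $A_{i+1}$.

For $r\le r'$, the average of its $k$-th derivative over $B(z,r)$ lies within $2\theta$ of $A_i$. For $r\ge r'$, that average has changed by at most $\theta(\rho/r')^n$. So the inequality $\underline H_v(z)>1-\kappa^2/2$ persists if $\rho$ is small.

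After $m$ such steps, each arbitrarily small in $\|\cdot\|$, we have $v\in\mathcal X_0$ with
$$D^kv(z)=\lambda a\otimes e_2^k,\qquad\underline H_v(z)>1-\kappa^2/2.$$

*Step 3: leaving $\mathcal F$.* Apply Proposition 5(I) with $G=\{x\in B(x_0,r_0):\underline H_v(x)>1-\kappa^2/2\}$. For $x\in\Gamma$, the averages of $D^ku$ and $D^kv$ over $B(x,r)$ agree when $r\le\varrho$. For $\varrho<r\le r_0$ they differ by at most $2\sigma/|B(0,\varrho)|$. Since $\varrho$ does not depend on $\sigma$, we get $\underline H_u\ge1-\kappa^2$ on $\Gamma$ for small $\sigma$.

Suppose an $s$-variation $\varphi$ of $u$ satisfies the first condition in (8). Lemma 3 gives $J\varphi=0$ on $\Gamma$, and then (4) gives $J\varphi(y)=0$. Thus $u\notin\mathcal F$, and $\mathcal F$ is nowhere dense.

*Step 4: conclusion.* A typical $u$ has $H(D^ku)=1$ a.e. and lies in none of the countably many sets $\mathcal F$ with rational parameters. Suppose such a $u$ is not minimal on an open set $V$ with $|\Omega\setminus V|>0$. Then, for some rational $s$, it has an $s$-variation $\varphi$ with $\emptyset\ne V_\varphi\subset V$.

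Choose a rational $y\in V_\varphi$ and $j$ with $|J\varphi(y)|\ge1/j$. Choose a density point of $\Omega\setminus V$ that is also a Lebesgue point of $D^ku$ with $H(D^ku)=1$. Every sufficiently small rational ball $B$ containing this point satisfies (8) and $H((D^ku)_B)\ge1-\kappa_1$. Hence $u$ lies in one of the sets $\mathcal F$, a contradiction.

### The case $(k,N)=(2,1)$

Given $s,B,y,j$, let $\mathcal F'$ be the set of $u\in\mathcal X$ that have an $s$-variation $\varphi$ vanishing on $B$, with $|J\varphi(y)|\ge1/j$. It is closed by (7).

Fix $\lambda\in(s,1)$ and $z\in B\setminus\{y\}$. By Lemmas 1 and 2, the maps $v\in\mathcal X_0$ satisfying hypothesis (II) of Proposition 5 are dense. The proposition, with $G=B$, shows that $\mathcal F'$ is nowhere dense.

A map that is not minimal on some $V\Subset\Omega$ belongs to a set $\mathcal F'$ with rational parameters. This completes the proof of Theorem B. ∎

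## 6. Proof of Theorem A

Now $\Omega$ is any bounded open set and $g$ is arbitrary. If $\varphi\in W_0(V)$ and $V'$ is a component of $V$, then $\varphi\mathbf 1_{V'}\in W_0(V')$. It therefore suffices to find a map that is minimal on every domain $V\subset\Omega$.

Consider pairs $(O,u)$, where $O\subset\Omega$ is open, possibly empty, and $u\in g+W_0(\Omega)$. Define the nonempty compact set
$$\mathcal S(O,u)=\{v\in u+W_0(O):E(v,W)\le E(u,W)\text{ for every component }W\text{ of }O\}.$$
Write $(O',u')\preceq(O,u)$ if $O'\subset O$ and $u'\in\mathcal S(O,u)$. In that case
$$\mathcal S(O',u')\subset\mathcal S(O,u).\tag{9}$$
Indeed, each component of $O'$ lies in a component of $O$, and every $v\in\mathcal S(O',u')$ has $D^kv=D^ku'$ a.e. outside $O'$. Thus $\preceq$ is a preorder.

Call $(O,u)$ *good* if every $v\in\mathcal S(O,u)$ is minimal on every domain $V\subset\Omega$ that is not contained in $O$. The pair $(\Omega,g)$ is vacuously good.

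Every chain of good pairs $(O_i,u_i)$ has a good lower bound. To see this, let $O_\infty$ be the interior of $\bigcap O_i$. By (9) and compactness, we can choose $u_\infty\in\bigcap\mathcal S(O_i,u_i)$. A domain that is not contained in $O_\infty$ fails to be contained in some $O_i$. So $(O_\infty,u_\infty)$ is good, by (9).

By Zorn's lemma there is a good pair $(O,u)$ such that
$$(O',u')\text{ good and }(O',u')\preceq(O,u)\quad\Longrightarrow\quad(O,u)\preceq(O',u').\tag{10}$$
Fix a component $W$ of $O$, and put
$$L_W=E(u,W),\qquad\mathcal X_W=\{v\in u|_W+W_0(W):E(v,W)\le L_W\}.$$

**Claim 1.** *The map $u$ is minimal on $W$.*

Otherwise some $u'\in u+W_0(W)$ has $E(u',W)<L_W$. Then $(O,u')\preceq(O,u)$, and $(O,u')$ is good by (9). But $u\notin\mathcal S(O,u')$, which contradicts (10).

**Claim 2.** *Some $g_W\in\mathcal X_W$ has $E(g_W,B)<L_W$ for every ball $B\Subset W$.*

Let $W'$ be the union of all open balls $B\subset W$ such that $E(v,B)<L_W$ for some $v\in\mathcal X_W$. Put $O'=(O\setminus W)\cup W'$.

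We check that $(O',u)$ is good. Let $v\in\mathcal S(O',u)$, and let $V$ be a domain not contained in $O'$. If $V\not\subset O$, then $v$ is minimal on $V$ by (9). Otherwise $V\subset W$ and $V\not\subset W'$. Suppose $\varphi\in W_0(V)$ satisfied $E(v+\varphi,V)<E(v,V)$. Since $E(v,W)\le L_W$, we would have $(v+\varphi)|_W\in\mathcal X_W$ and $E(v+\varphi,V)<L_W$. This would force $V\subset W'$. So $v$ is minimal on $V$.

By (10), $W'=W$. Cover $W$ by countably many balls $B_i$, $i\ge1$, with maps $v_i\in\mathcal X_W$ such that $E(v_i,B_i)<L_W$. Put $g_W=\sum2^{-i}v_i\in\mathcal X_W$. By convexity, $E(g_W,B_i)<L_W$ for every $i$. Each ball $B\Subset W$ is covered by finitely many $B_i$, which proves Claim 2.

By Claim 2, Theorem B(3) applies to $\mathcal X_W$. It gives $u_W\in\mathcal X_W$ that is minimal on every open $V\subset W$ with $|W\setminus V|>0$. If instead $|W\setminus V|=0$, then Claim 1 gives, for every $\varphi\in W_0(V)$,
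$$E(u_W+\varphi,V)=E(u_W+\varphi,W)\ge L_W\ge E(u_W,V).$$
So $u_W$ is minimal on every open subset of $W$.

Define $u_*=u_W$ on each component $W$ of $O$, and $u_*=u$ elsewhere. The maps obtained by making finitely many of these replacements lie in the compact set $\mathcal S(O,u)$ and converge pointwise to $u_*$. Hence $u_*\in\mathcal S(O,u)$.

If a domain $V$ is contained in $O$, it lies in one component, and $u_*$ is minimal on $V$ by construction. On every other domain, $u_*$ is minimal because $(O,u)$ is good. Thus $u_*$ is an absolute minimiser. ∎

## 7. Proof of Corollary C

(a) We use Kirszbraun's theorem: a Lipschitz map from a subset of $\mathbb R^n$ to $\mathbb R^N$ extends to $\mathbb R^n$ with the same Lipschitz constant. Extend the boundary data to a Lipschitz map $g$ on $\mathbb R^n$. Theorem A, with $k=1$ and the operator norm, gives an absolute minimiser $u$, which is Lipschitz on $\mathbb R^n$.

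Let $V\subset\Omega$ be open, and let $v$ be a Kirszbraun extension of $u|_{\partial V}$. Then $(v-u)\mathbf 1_V\in W_0(V)$, so
$$E(u,V)\le E(v,V)\le\operatorname{Lip}(u,\partial V).$$
The Lipschitz map $v+(u-v)\mathbf 1_V$ therefore has derivative of norm at most $\operatorname{Lip}(u,\partial V)$ a.e. in $\mathbb R^n$. Hence $\operatorname{Lip}(u,V)\le\operatorname{Lip}(u,\partial V)$. The reverse inequality follows by continuity.

(b) Here $H(D^kg)=x_1$, so Theorem B applies with $L=1$. Every $u\in g+W_0(\Omega)$ satisfies $\partial_1^{k-1}u=a\,x_1^2/2$ on the edge $[0,1]e_1$. This function has Lipschitz constant $1$, so $E(u,\Omega)\ge1$ by (1).

Every element of $\mathcal X$ is therefore minimal on all open sets of full measure. By Theorem B, a typical element is an absolute minimiser that is not $C^k$ on any ball. The compact convex set $\mathcal X$ contains $g$ and its small compactly supported perturbations, so it has no isolated points. Its residual subsets are therefore uncountable.

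(c) Apply Theorem B(2) on each component of $\Omega$, with one fixed $L>E(g,\Omega)$. ∎
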